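\documentclass[10pt,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\A}{\mathrm{A}}
\newcommand{\Aut}{\mathrm{Aut}}
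\DeclareMathOperator{\Sd}{Sd}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{The automorphism group of a probability space is acyclic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the group of measure-preserving transformations of the unit interval is acyclic as a discrete group. This settles the finite-measure counterpart of a theorem of de la Harpe and McDuff from 1983, and extends to all degrees Fathi's result of 1978 that the group is perfect. We also show that the group is boundedly acyclic. We realise it as a topological full group and prove that the underlying groupoid has no homology apart from total mass. This calculation also determines the homology of measurable analogues of the labelled Thompson groups and of the Higman--Thompson groups.
\end{abstract}
\maketitle

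\section*{Introduction}

A group is \emph{acyclic} when its integral homology, taken with the discrete topology, vanishes in all positive degrees. Very large transformation groups often have this property. Mather \cite{Mat71} established it for the compactly supported homeomorphisms of $\bR^n$. De la Harpe and McDuff \cite{dlHM83} did so for infinite symmetric groups, for the unitary group of an infinite-dimensional Hilbert space, and for the measure-preserving transformations of a non-atomic Lebesgue space of \emph{infinite} measure. Many further examples, together with their bounded cohomology, are treated in \cite{FFMN24}. These proofs need room for infinitely many copies of the transformations under consideration. Mitotic and binate groups \cite{BDH80,Ber89} abstract this feature.

A more recent source of examples is the work of Szymik and Wahl \cite{SW19} on Thompson's group $V$, which Li \cite{Li25} extended to topological full groups. Palmer and Wu \cite{PW25} used Li's results to prove that labelled Thompson groups and twisted Brin--Thompson groups are acyclic. They express the group as the full group of an ample groupoid and then calculate the homology of the groupoid instead. Duplication is again the reason for the vanishing, since their unit spaces are equivalent to two copies of themselves.

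An invariant probability measure rules out duplication. Let $(X,\mu)$ be the unit interval with Lebesgue measure, and let $\Aut(X,\mu)$ be the group of its invertible measure-preserving transformations, modulo null sets. Fathi \cite{Fat78} proved that this group is simple, so its first homology vanishes. Keane \cite{Kea70} proved that it is contractible as a topological group, but this does not determine its homology as a discrete group. It is not binate, because it has finitely generated subgroups with trivial centraliser. Moreover, the most familiar full group with an invariant measure, the group of interval exchanges, has non-zero homology in every degree \cite{KLMMS24}. The theorem of de la Harpe and McDuff therefore leaves the following question.

\begin{ques}\label{ques:main}
Is $\Aut(X,\mu)$ acyclic?
\end{ques}

As far as we are aware, the answer was not known in any degree $n\geq 2$.

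\subsection*{Measure-preserving transformations.}
Our main result answers Question \ref{ques:main}.

\begin{athm}[Theorem \ref{thm:acyclic}]\label{athm:A}
The group $\Aut(X,\mu)$ is acyclic.
\end{athm}

The construction behind it also controls the size of fillings.

\begin{athm}[Theorem \ref{thm:bounded}]\label{athm:B}
The group $\Aut(X,\mu)$ is boundedly acyclic: $H^n_b(\Aut(X,\mu);\bR)=0$ for all $n\geq1$.
\end{athm}

Thus every central extension of $\Aut(X,\mu)$ splits, and probability-preserving actions have no characteristic classes, ordinary or bounded. By \cite[Theorem 5.2]{FFLM23}, the group is universally boundedly acyclic. Since an acyclic space has the bordism groups of a point, Theorem \ref{athm:A} also yields an extension theorem for actions.

\begin{cor}
Let $M$ be a closed, connected, oriented, null-cobordant manifold. Every measure-preserving action of $\pi_1(M)$ on $(X,\mu)$ extends to a measure-preserving action of $\pi_1(W)$ on $(X,\mu)$, for some compact connected oriented manifold $W$ with boundary $M$.
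\end{cor}

The point is that the probability space is not enlarged, as it would be by coinduction. The next corollary has the same feature. It follows from Theorem \ref{athm:A} and Fathi's theorem by repeatedly adjoining the countably many elements needed to fill all cycles and to witness simplicity.

\begin{cor}
Every countable subgroup of $\Aut(X,\mu)$ lies in a countable, simple, acyclic subgroup of $\Aut(X,\mu)$.
\end{cor}

\subsection*{Labels and slopes.}
For a discrete group $G$, let $\A(G)$ be the semi-direct product of $\Aut(X,\mu)$ with the group of measurable maps $X\to G$ that have finite image. This is the measure-preserving counterpart of the labelled Thompson group $V(G)$. Whereas $V(G)$ is always acyclic \cite{PW25}, the group $\A(G)$ retains the real homology of $G$.

\begin{athm}[Theorem \ref{thm:labels}]\label{athm:C}
In positive degrees, $H_*(\A(G);\bZ)$ is additively isomorphic to the free graded-commutative $\bQ$-algebra on $\bigoplus_{n\geq1}H_n(G;\bR)$. In particular, $\A(G)$ is acyclic if and only if $G$ is rationally acyclic.
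\end{athm}

For a subgroup $\Delta\leq\bR_{>0}$, let $\A_\Delta$ be the group of invertible non-singular transformations of $(X,\mu)$ whose Radon--Nikodym derivative takes finitely many values, all in $\Delta$.

\begin{athm}[Theorem \ref{thm:slopes}]\label{athm:D}
The group $\A_\Delta$ is acyclic for every $\Delta$.
\end{athm}

\begin{rem}
When $\Delta$ is generated by an integer $d\geq2$, the group $\A_\Delta$ is the measurable version of the Higman--Thompson group $V_d$. The latter is acyclic only for $d=2$ \cite{SW19}.
\end{rem}

\subsection*{Strategy and outline.}
We follow the method of Palmer and Wu \cite{PW25}. In \S\ref{sec:groupoids} we realise $\Aut(X,\mu)$ as the full group of an ample groupoid $\cM$ on the Stone space of the measure algebra, so that Li's theorems reduce Theorem \ref{athm:A} to a calculation of $H_*(\cM)$. In \cite{PW25} the analogous calculation rests on a direct factor with vanishing homology. The groupoid $\cM$ has no such factor, since $H_0(\cM)=\bR$. Its classes are represented by cycles in measured simplicial complexes, and we prove in \S\ref{sec:reflections} that two cycles which cover a common cycle are homologous. This is the main new ingredient. In \S\ref{sec:homology} we deduce that $H_n(\cM)=0$ for $n\geq1$ and prove the four theorems. As in \cite{PW25}, labels are then handled by the K\"unneth formula and an extra group of symmetries by a spectral sequence.

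Several other ideas are borrowed. Measured cycles occur in the theory of foliated simplicial volume \cite{Sch05}. The pattern of commuting involutions in \S\ref{sec:reflections} is that of Davis's reflection trick \cite{Dav83}. We build them from relatively independent joinings \cite{Fur77}, maintaining a condition modelled on Shelah's independent systems \cite{She90}. The resolution of a cycle by pairing its facets in \S\ref{subsec:aut} is in the spirit of Gaifullin \cite{Gai08}, and the use of retractions there follows Januszkiewicz and \'Swi\k{a}tkowski \cite{JS10}.

\section{Groupoids and measured complexes}\label{sec:groupoids}

Here we set up the groupoid and a concrete model for its homology. For ample groupoids $\cG$, their topological full groups $F(\cG)$ and their homology we refer to \cite{Mat12,PW25}. All measure spaces are standard, all maps between them are measurable, and null sets are ignored. A measure space is \emph{diffuse} if it has no atoms.

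\subsection{Homology of topological full groups.}
An ample groupoid has \emph{comparison} if the following holds for non-empty compact open sets of units $U,U'$. Whenever $\nu(U)<\nu(U')$ for every non-zero invariant Radon measure $\nu$, there is a compact open bisection with source $U$ and range inside $U'$.

\begin{thm}[{\cite[Theorems A and B]{Li25}}]\label{thm:Li}
Let $\cG$ be an ample groupoid with locally compact Hausdorff unit space. There is a connective spectrum $\bK(\cG)$ with $H_*(\bK(\cG))\cong H_*(\cG)$. If $\cG$ is minimal, has comparison and has no isolated units, then $H_*(F(\cG))\cong H_*(\Omega^\infty_0\bK(\cG))$.
\end{thm}

The groupoid is not required to be second countable.

\begin{cor}\label{cor:Li}
Suppose that $\cG$ satisfies all the hypotheses of Theorem \ref{thm:Li} and that $H_n(\cG)$ is a $\bQ$-vector space for each $n\geq0$. Then, in positive degrees, $H_*(F(\cG);\bZ)$ is additively isomorphic to the free graded-commutative $\bQ$-algebra on $\bigoplus_{n\geq1}H_n(\cG)$.
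\end{cor}
\begin{proof}
A connective spectrum whose integral homology groups are $\bQ$-vector spaces is rational. Hence $\Omega^\infty_0\bK(\cG)\simeq\prod_{n\geq1}K(H_n(\cG),n)$, and this space has the stated homology.
\end{proof}

\subsection{The groupoid of a probability space.}
Let $\hat X$ be the Stone space of the measure algebra of $(X,\mu)$. Its clopen sets $\hat A$ correspond to the measurable sets $A\subseteq X$. A measure-preserving bijection $A\to B$ induces a homeomorphism $\hat A\to\hat B$. We let $\cM$ be the groupoid of germs of these homeomorphisms.

\begin{lem}\label{lem:M}
The groupoid $\cM$ satisfies all the hypotheses of Theorem \ref{thm:Li}, and $F(\cM)=\Aut(X,\mu)$.
\end{lem}
\begin{proof}
Two partial isomorphisms have the same germ exactly at the points of $\hat B$, where $B$ is the set on which they agree. So $\cM$ is ample and Hausdorff. By compactness, its compact open bisections are precisely the partial isomorphisms, which identifies $F(\cM)$.

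Since $\mu$ is diffuse, $\hat X$ has no isolated points, and $A$ is isomorphic to a subset of $B$ whenever $\mu(A)\leq\mu(B)$. This gives comparison, because $\mu$ defines an invariant Radon measure on $\hat X$. It also gives minimality, because $X$ can be covered by finitely many copies of any set of positive measure.
\end{proof}

Let $C_n(\cM)$ be the additive group of signed measures on $X^{n+1}$ generated by the measures
\begin{equation}\label{eq:generator}
(g_0,\ldots,g_n)_*(\mu|_A),\qquad g_i\in\Aut(X,\mu),\quad A\subseteq X.
\end{equation}
Let $\partial$ be the alternating sum of the push-forwards that forget one coordinate. This is the usual complex $C_c(\cM^{(n)},\bZ)$ defining $H_*(\cM)$. Indeed, \eqref{eq:generator} corresponds to the indicator function of the set of composable strings of germs $g_0\xi\leftarrow\cdots\leftarrow g_n\xi$ with $\xi\in\hat A$, and two such sets are disjoint exactly when the measures are mutually singular.

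The group $H_0(\cM)$ is generated by the measurable sets, subject to additivity and to the identification of sets of equal measure. Thus total mass gives an isomorphism $H_0(\cM)\cong\bR$.

\subsection{Measured complexes.}

\begin{defn}
A \emph{measured complex} is a Borel simplicial complex $Z$, with uniformly bounded vertex degrees, together with a finite measure $m$ on its vertex set. We require $m$ to be invariant under every partial bijection that moves each vertex within its connected component. We call $Z$ \emph{diffuse} if $m$ is.
\end{defn}

The set of simplices of $Z$ inherits a measure, also written $m$: choose a vertex in each simplex, and integrate counting measure over the chosen vertex. By invariance the choice does not matter. In the same way we measure the set of tuples $\bx=(x_0,\ldots,x_n)$ of vertices, with repetitions allowed, that span a simplex. Let $C_n(Z)$ be the group of bounded integer-valued functions on this set, with the usual boundary $\partial=\sum(-1)^id_i$.

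The barycentric subdivision $\Sd Z$ is again a measured complex. It is \emph{flag}, meaning that pairwise adjacent vertices always span a simplex. There is a chain map $C_*(Z)\to C_*(\Sd Z)$ given by
\begin{equation}\label{eq:Sd}
\Sd(x_0,\ldots,x_n)=\sum_{\pi\in\mathrm{Sym}\{0,\ldots,n\}}\sgn(\pi)\bigl(\{x_{\pi0}\},\{x_{\pi0},x_{\pi1}\},\ldots,\{x_{\pi0},\ldots,x_{\pi n}\}\bigr).
\end{equation}
It vanishes on tuples with a repeated entry.

A \emph{placement} of a finite diffuse measure space is a map to $X$ that is injective and measure-preserving on each piece of some finite partition. Placements always exist. Let $f$ be a placement of the vertex set of a diffuse complex $Z$. For $z\in C_n(Z)$, let $f_*z$ be the push-forward of the signed measure $z\,dm$ under $\bx\mapsto(fx_0,\ldots,fx_n)$. Each coordinate of this map is a placement of the space of tuples. Hence $f_*$ is a chain map $C_*(Z)\to C_*(\cM)$.

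\begin{lem}\label{lem:classes}
Let $z$ be an $n$-cycle in a diffuse measured complex $Z$.
\begin{enumerate}
\item The class $[z]\in H_n(\cM)$ of $f_*z$ does not depend on $f$, and $[\Sd z]=[z]$.
\item If $n\geq1$ and the components of $Z$ have bounded finite size, then $[z]=0$.
\end{enumerate}
Moreover, every element of $H_n(\cM)$ is of the form $[z]$ for some $Z$ and $z$.
\end{lem}
\begin{proof}
(1) Let $g$ be any placement of the vertex set of $\Sd Z$. For a tuple $\bx$, define a formal combination of tuples of points of $X$ recursively by
\[
h(\bx)=f(x_0)*\bigl(f(\bx)-g(\Sd\bx)-h(\partial\bx)\bigr),
\]
where $a*{}$ means inserting $a$ as the first entry. By induction, $\partial h+h\partial=f-g\Sd$. Now $h(\bx)$ is given by a formula that depends only on $n$, and every entry occurring in it has the form $f(x_i)$ or $g(\{x_i\mid i\in J\})$. Each of these is a placement of the space of tuples. Integrating $h$ against $z\,dm$ therefore gives an element of $C_{n+1}(\cM)$ with boundary $f_*z-g_*\Sd z$. Since $f$ and $g$ were arbitrary, both statements follow.

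(2) Choose $f$ to be constant on components. Then $f_*z$ is supported on the diagonal of $X^{n+1}$. The diagonal measures form a subcomplex whose differentials are alternately zero and bijective, and which is exact in positive degrees.

Finally, write a given cycle in $C_n(\cM)$ as a finite combination of measures \eqref{eq:generator}. Let $Z$ have vertex set $X$, and take as simplices the non-empty subsets of the sets $\{g_0x,\ldots,g_nx\}$, $x\in A$, for these finitely many measures. The chain map $\mathrm{id}_*\colon C_*(Z)\to C_*(\cM)$ is injective and its image contains the given cycle.
\end{proof}

\begin{defn}
A \emph{covering} is a simplicial map $p\colon Z'\to Z$ of measured complexes that pushes the vertex measure forward to the vertex measure, and maps the closed star of each vertex isomorphically onto the closed star of its image. It is \emph{diffuse} if $Z'$ is.
\end{defn}

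A covering also pushes forward the measure on simplices to the measure on simplices, and its barycentric subdivision is a covering. If $z$ is a cycle in $Z$, then $p^*z=z\circ p$ is a cycle in $Z'$.

\section{Reflections of measured complexes}\label{sec:reflections}

In this section we show that $[p^*z]$ is the same for all diffuse coverings $p$ of a given complex. Two such coverings need not be isomorphic. We will instead match their vertex stars, in such a way that the matchings commute wherever they overlap.

\subsection{The setting}\label{subsec:setting}
Fix a measured flag complex $Z$, possibly with atoms, and a chain $z\in C_n(Z)$. Colour the vertices of $Z$ measurably with colours $1,\ldots,k$, so that distinct vertices at distance at most $3$ have different colours. This is possible by \cite[Proposition 4.6]{KST99}. Fix also a finite $\bZ/2$-vector space $E$, an element $e_v\in E$ for each colour $v$, and a diffuse covering $p_e\colon Z_e\to Z$ for each $e\in E$.

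Let $\tilde Z=\bigsqcup_eZ_e$, with projection $p\colon\tilde Z\to Z$ and the pulled-back colouring. This complex is flag, since pairwise adjacent vertices project to a simplex, which can be lifted in the star of one of them. Also, distinct vertices of $\tilde Z$ at distance at most $3$ have different colours. For distances $1$ and $2$ this follows from injectivity on stars. A geodesic of length $3$ with endpoints of the same colour would project to the boundary of a $2$-simplex, and such a path has only closed lifts.

For a non-empty set $J$ of colours, let $Y_J$ be the measure space of simplices of $\tilde Z$ whose set of colours is $J$. If $J\subseteq K$, then the face map $Y_K\to Y_J$ is injective and measure-preserving, and we use it to regard $Y_K$ as a subset of $Y_J$. We abbreviate $\{v\}$ to $v$ and $J\cup\{v\}$ to $Jv$.

\begin{thm}\label{thm:reflections}
There are measure-preserving involutions $t_v$ of $Y_J$, for all $J$ and all $v\in J$, with the following properties.
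\begin{itemize}
\item[(R1)] If $v\in J\subseteq K$, then the involution $t_v$ of $Y_J$ restricts to the involution $t_v$ of $Y_K$.
\item[(R2)] The involutions $t_v$ of $Y_J$, for $v\in J$, commute with one another.
\item[(R3)] If $y$ lies in $Z_e$, then $t_vy$ lies in $Z_{e+e_v}$. The chain $p^*z$ takes the same value on a tuple spanning $y$ as on the identically coloured tuple spanning $t_vy$.
\end{itemize}
\end{thm}

\subsection{Finite approximations}
We obtain the involutions as limits of permutations of finite partitions. The parts of a partition are called \emph{cells}, and null cells are discarded. We write $H$ for Shannon entropy, computed after normalising the measure of the space in question.

An \emph{up-set of $K$} is a family of non-empty subsets of $K$ that is closed under passing to larger subsets of $K$. A real function $\phi$ on up-sets is \emph{modular} if $\phi(\cU)+\phi(\cU')=\phi(\cU\cup\cU')+\phi(\cU\cap\cU')$.

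\begin{defn}
A \emph{finite system} consists of a finite partition $\cP_J$ of each $Y_J$ and, for $v\in J$, a measure-preserving involution $t_v$ of the set of cells of $\cP_J$, subject to three conditions.
\begin{itemize}
\item[(S1)] If $J\subseteq K$, then each cell $D$ of $\cP_K$ is a union of cells of $\cP_J$. If $a\subseteq D$ is one of them and $v\in J$, then $t_va\subseteq t_vD$.
\item[(S2)] The involutions of $\cP_J$ commute with one another.
\item[(S3)] For an up-set $\cU$ of $K$, put $\cP_\cU=\bigvee_{J\in\cU}\cP_J|_{Y_K}$. Then $\cU\mapsto H(\cP_\cU)$ is modular for every $K$ with $m(Y_K)>0$.
\end{itemize}
One system \emph{extends} another if its partitions are finer and its involutions induce those of the other.
\end{defn}

Since $\cP_{\cU\cap\cU'}$ is coarser than both $\cP_\cU$ and $\cP_{\cU'}$, the quantity
\begin{equation}\label{eq:defect}
H(\cP_\cU)+H(\cP_{\cU'})-H(\cP_{\cU\cup\cU'})-H(\cP_{\cU\cap\cU'})
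\end{equation}
is a conditional mutual information. So it is non-negative for every probability measure on $Y_K$, and (S3) says exactly that $\cP_\cU$ and $\cP_{\cU'}$ are conditionally independent given $\cP_{\cU\cap\cU'}$.

If a simplex $y$ has a face with colours $J$, we write $\lambda_J(y)$ for the cell of $\cP_J$ that contains this face. We call it a \emph{label} of $y$.

\begin{lem}\label{lem:start}
There is a finite system with the following property. On each cell of $\cP_J$, the index $e$ and the values of $p^*z$ mentioned in \textup{(R3)} are constant, and $t_v$ adds $e_v$ to the former and preserves the latter.
\end{lem}
\begin{proof}
Define the \emph{type} of a vertex $x$ of $Z$ by induction on its colour. It records the colour of $x$, the coloured closed star of $x$ with the values of $z$ on it, and the types of those neighbours of $x$ that have smaller colour. There are finitely many types.

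Partition $Y_J$ according to the pair $(e,\tau)$, where $y$ lies in $Z_e$ and $\tau$ is the type of the vertex of $p(y)$ with colour $\min J$. Put $t_v(e,\tau)=(e+e_v,\tau)$. This preserves the measures of cells because every $p_e$ is a covering. Condition (S2) and the stated property are clear. For $J\subseteq K$, the type $\tau$ determines whether $y\in Y_K$ and, if so, the type of the vertex with colour $\min K$. This gives (S1).

On $Y_K$, the partition $\cP_J$ depends only on $\min J$ and becomes finer as $\min J$ increases. So for $\cU\neq\varnothing$ we have $\cP_\cU=\cP_j|_{Y_K}$, where $j$ is the largest element of $K$ such that $K\cap[j,k]\in\cU$. It follows that $\cP_{\cU\cap\cU'}$ is the coarser of $\cP_\cU$ and $\cP_{\cU'}$, while $\cP_{\cU\cup\cU'}$ is the finer. This gives (S3).
\end{proof}

We will use (S3) through the next lemma. For a cell $P$, we write $H_P$ for entropy with respect to the normalised measure on $P$.

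\begin{lem}\label{lem:conditional}
Consider a finite system, a set of colours $L$ not containing $v$, and a cell $P\in\cP_v$ with $P\subseteq Y_{Lv}$.
\begin{enumerate}
\item Let $\cW$ be a family of non-empty subsets of $L$. The joint distribution of $(\lambda_J)_{J\in\cW}$ on $P$ depends on $P$ only through the labels $(\lambda_{Jv})_{J\in\cW}$, which are constant on $P$.
\item The function $\cU\mapsto H_P(\cP_\cU)$ on up-sets of $Lv$ is modular.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\cU_v$ be the up-set of all subsets of $Lv$ containing $v$, so that $\cP_{\cU_v}=\cP_v|_{Y_{Lv}}$. Its intersection with the up-set generated by $\cW$ is generated by the sets $Jv$ with $J\in\cW$. So (1) is an instance of (S3).

For (2), the function $H(\cP_\cU\mid\cP_v)=H(\cP_{\cU\cup\cU_v})-H(\cP_{\cU_v})$ is modular. It is a weighted average of the functions $H_P(\cP_\cU)$, and \eqref{eq:defect} is non-negative for each $H_P$. Hence \eqref{eq:defect} vanishes for each $H_P$.
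\end{proof}

\begin{prop}\label{prop:step}
Given a finite system, a colour $v$ and a finite partition $\cQ_0$ of $Y_v$, there is an extension of the system whose partition of $Y_v$ refines $\cQ_0$. Moreover, for each non-empty $J$ not containing $v$, its partition of $Y_{Jv}$ refines $\cP_J|_{Y_{Jv}}$.
\end{prop}
\begin{proof}
The idea is to supply every label near a vertex of colour $v$ with a mirror image, chosen as independently as possible.

\textbf{1.} \emph{The mirror labels.}
Suppose that $v\notin K$ and $y\in Y_K$. Let $L(y)\subseteq K$ be the set of colours of those vertices of $y$ that have a neighbour of colour $v$. These neighbours lie within distance $3$ of each other, so they are all the same vertex $x(y)$. As $\tilde Z$ is flag, the face of $y$ with colours $J$ lies in $Y_{Jv}$ if and only if $J\subseteq L(y)$. For $L\neq\varnothing$, the map $y\mapsto x(y)$ identifies
\[
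Y_{K,L}=\{y\in Y_K\mid L(y)=L\}
\]
with a subset of $Y_{Lv}\subseteq Y_v$, preserving measure.

Choose a finite partition $\cQ$ of $Y_v$ that refines $\cQ_0$ and $\cP_v$, and is so fine that every $Y_{K,L}$ is a union of cells on each of which all the labels $\lambda_J$, $J\subseteq K$, are constant. In particular, $\cQ$ refines $\cP_J$ on $Y_{J,J}=Y_{Jv}$. Let $q(x)$ be the cell of $\cQ$ containing $x$. Since $Y_v$ is diffuse, there is a map $q'\colon Y_v\to\cQ$ such that
\begin{equation}\label{eq:joining}
m(q=a,\ q'=b)=\begin{cases}m(a)m(b)/m(P)&\text{if $a\subseteq P$ and $b\subseteq t_vP$ for some $P\in\cP_v$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
In words, on any cell of $\cQ$ inside $P$, the distribution of $q'$ is that of $q$ on $t_vP$.

Let $J$ be non-empty with $v\notin J$. If $x\in Y_{Jv}$, then $q'(x)\subseteq Y_{Jv}$ by (S1), so $q'(x)$ lies in a cell of $\cP_J$. Call this cell $\lambda'_J(x)$. By Lemma \ref{lem:conditional}(1), for $a,b\in\cP_J$ we have
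\begin{equation}\label{eq:joining-J}
m(\lambda_J=a,\ \lambda'_J=b)=\begin{cases}m(a)m(b)/m(D)&\text{if $a\subseteq D$ and $b\subseteq t_vD$ for some $D\in\cP_{Jv}$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

\textbf{2.} \emph{The new system.}
Let $\cP'_v$ be the partition of $Y_v$ by the values of $(q,q')$. For non-empty $J$ with $v\notin J$, let $\cP'_{Jv}$ be the partition of $Y_{Jv}$ by the values of $(\lambda_J,\lambda'_J)$. Let $\cP'_J$ agree with $\cP'_{Jv}$ on $Y_{Jv}$ and with $\cP_J$ on the rest of $Y_J$.

On $\cP'_v$ and $\cP'_{Jv}$ put $t_v(a,b)=(b,a)$. For $w\in J$, put $t_w(a,b)=(t_wa,t_wb)$ on the cells of $\cP'_{Jv}$, and let $t_w$ act as before on the other cells of $\cP'_J$. These maps permute the non-null cells and preserve their measures. For $t_v$, this is the symmetry of \eqref{eq:joining} and \eqref{eq:joining-J}. For $t_w$, it follows from \eqref{eq:joining-J} and the equality $t_wt_vD=t_vt_wD$. The same formulas show that the new involutions induce the old ones.

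Condition (S2) is immediate. Condition (S1) holds because $q'$ determines $\lambda'_J$, and $\lambda'_J$ determines $\lambda'_K$ for $J\subseteq K$, by the same inclusions of cells as for the unprimed labels. The required refinement properties hold by construction. It remains to verify (S3), which we do in two cases.

\textbf{3.} \emph{Condition \textup{(S3)} when $v\notin K$.}
Let $\cU$ be an up-set of $K$. The cell of $\cP'_\cU$ containing $y$ is specified by the cell of $\cP_\cU$ containing $y$, together with the labels $\lambda'_J$ for $J$ in
\[
\cW=\{J\in\cU\mid J\subseteq L(y)\}.
\]
By (S1), the family $\cW$ is constant on cells of $\cP_\cU$. If it is non-empty, its largest member is $L=L(y)$.

In that case, condition on the cell of $\cQ$ in $Y_{K,L}$ that contains $y$, and let $P(y)\in\cP_v$ be the cell containing $x(y)$. By \eqref{eq:joining}, the family $(\lambda'_J)_{J\in\cW}$ is then distributed as $(\lambda_J)_{J\in\cW}$ is on $t_vP(y)$. By Lemma \ref{lem:conditional}(1) and (S1), this distribution depends only on the values on $P(y)$ of the labels $\lambda_{Jv}$, $J\in\cW$. These values are determined by the labels $\lambda_J(y)$, $J\in\cW$. We therefore get the same distribution by conditioning only on the cell of $\cP_\cU$. The chain rule for entropy now gives
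\[
H(\cP'_\cU)=H(\cP_\cU)+\frac1{m(Y_K)}\sum_{\varnothing\neq L\subseteq K}\int_{Y_{K,L}}H_{t_vP(y)}(\cP_{\beta_L\cU})\,dm(y).
\]
Here $\beta_L\cU=\{J\subseteq Lv\mid J\smallsetminus\{v\}\in\cU\}$ is the up-set of $Lv$ generated by $\cW$. The map $\beta_L$ preserves unions and intersections. So the right-hand side is modular in $\cU$, by (S3) and Lemma \ref{lem:conditional}(2).

\textbf{4.} \emph{Condition \textup{(S3)} when $v\in K$.}
In this step all entropies are computed on $Y_K$. For an up-set $\cU$ of $K$, let $\alpha\cU$ be the up-set of all non-empty $J\subseteq K$ with $Jv\in\cU$. The map $\alpha$ preserves unions and intersections.

Suppose first that $\{v\}\notin\cU$. Then $\alpha\cU$ is generated by the family $\cW$ of those of its members that avoid $v$, and $\cP'_\cU$ records the pairs $(\lambda_J,\lambda'_J)$ for $J\in\cW$. We apply Lemma \ref{lem:conditional}(1) as in Step 3, and use that $t_v$ permutes the cells of $\cP_v$ in $Y_K$ preserving their measures. This gives
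\[
H(\cP'_\cU)=H(\cP_{\alpha\cU})+H(\cP_{\alpha\cU}\mid\cP_v).
\]
Suppose next that $\{v\}\in\cU$. Then $\cP'_\cU$ records $(q,q')$, so its entropy is $H(\cQ)+H(\cQ\mid\cP_v)$. In this case $\alpha\cU$ is the up-set $\cU_{\max}$ of all non-empty subsets of $K$. On $Y_K$, the partition $\cQ$ refines $\cP_{\cU_{\max}}$, which refines $\cP_v$. Thus in both cases
\[
H(\cP'_\cU)=H(\cP_{\alpha\cU})+H(\cP_{\alpha\cU}\mid\cP_v)+2H(\cQ\mid\cP_{\cU_{\max}})\cdot\mathbf 1_{\{v\}\in\cU}.
\]
Each of the three terms is modular in $\cU$.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thm:reflections}]
Start from the system of Lemma \ref{lem:start} and apply Proposition \ref{prop:step} infinitely often, running cyclically through the colours. For each colour $v$, let $\cQ_0$ run through a sequence of partitions that generates the $\sigma$-algebra of $Y_v$. The resulting partitions of $Y_J$ generate its $\sigma$-algebra when $|J|=1$. They then do so for all $J$, by induction on $|J|$ and the last assertion of Proposition \ref{prop:step}.

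Each $t_v$ thus defines a measure-preserving involution of a dense subalgebra of the measure algebra of $Y_J$. It extends uniquely to the whole measure algebra and is induced by a measure-preserving involution of $Y_J$. Properties (R1) and (R2) follow from (S1) and (S2), and (R3) follows from Lemma \ref{lem:start}.
\end{proof}

\begin{cor}\label{cor:invariance}
Let $z$ be an $n$-cycle in a measured complex $Z$, possibly with atoms, and let $p_0,p_1$ be diffuse coverings of $Z$. Then $[p_0^*z]=[p_1^*z]$ in $H_n(\cM)$.
\end{cor}
\begin{proof}
By Lemma \ref{lem:classes}(1) we may subdivide, and so assume that $Z$ is flag. Apply Theorem \ref{thm:reflections} with $E=\bZ/2$ and $e_v=1$ for all $v$. Each $t_v$ reverses the sign of the cycle $\tilde z=p_0^*z-p_1^*z$.

The vertex set of $\Sd\tilde Z$ is the disjoint union of the spaces $Y_J$. On $Y_J$, choose a placement $g$ that is invariant under the finite group $\langle t_v\mid v\in J\rangle$. One is obtained by retracting $Y_J$ onto a measurable set of orbit representatives and placing that set.

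We claim that $g_*\Sd\tilde z=0$. Fix a sequence $(v_0,\ldots,v_n)$ of distinct colours, and identify the tuples coloured in this way with $Y_K$, where $K=\{v_0,\ldots,v_n\}$. Fix also a permutation $\pi$ in \eqref{eq:Sd}. The corresponding summand of $g_*\Sd\tilde z$ is the push-forward of $\pm\tilde z\,dm$ under a map $Y_K\to X^{n+1}$. The coordinates of this map apply $g$ to faces that all contain the colour $v=v_{\pi0}$. By (R1), the map is invariant under $t_v$. Since $t_v$ negates the signed measure, the summand is zero. This proves the claim, and so $[\tilde z]=[\Sd\tilde z]=0$.
\end{proof}

\section{Homology of some groups of measurable transformations}\label{sec:homology}

We first calculate the homology of $\cM$, and then that of two groupoids built from it. In each case Corollary \ref{cor:Li} converts the answer into the homology of the full group.

\subsection{Measure-preserving transformations}\label{subsec:aut}

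\begin{lem}\label{lem:torsion}
Let $z$ be an $n$-cycle in a diffuse measured complex $Z$, with $n\geq1$. Then $N[z]=0$ for an integer $N\geq1$ which does not change when the measure of $Z$ is rescaled.
\end{lem}
\begin{proof}
We will pass to a finite branched cover of $z$ that is a covering of a finite complex.

Replace $z$ by $\Sd z$. Then $d_iz=0$ for each $i$ separately. Indeed, $d_iz$ is supported on flags in which the size $i+1$ is the one missing, so these chains have disjoint supports. Let $T$ be the measure space of pairs $(\bx,j)$ with $1\leq j\leq|z(\bx)|$, and let $\epsilon\colon T\to\{\pm1\}$ be the sign of $z(\bx)$. We may assume that $T$ is not null. Since $d_iz=0$, there is a measure-preserving involution $s_i$ of $T$ that reverses $\epsilon$ and does not change the vertices $x_l$ with $l\neq i$.

This defines an action on $T$ of $\Gamma=\langle s_0,\ldots,s_n\mid s_i^2=1\rangle$. For $I\subseteq\{0,\ldots,n\}$, let $\Gamma_I=\langle s_l\mid l\notin I\rangle$, and let $r_I\colon\Gamma\to\Gamma_I$ be the retraction that kills $s_i$ for $i\in I$. The group $\Gamma_i$ preserves $x_i$, so its orbits have bounded size. Being finitely generated, it acts through a finite quotient.

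Write $\epsilon$ also for the character of $\Gamma$ that sends each $s_i$ to $-1$. Let $\Theta$ be the quotient of $\Gamma$ by the normal subgroup of those $\gamma$ such that $\epsilon(\gamma)=1$ and $r_I(\gamma)$ acts trivially on $T$ for all $I\neq\varnothing$. This is a finite group. Let $\Theta_I$ be the image of $\Gamma_I$. We have the following two properties.
\begin{itemize}
\item[(a)] The action of $\Gamma_i$ on $T$ factors through $\Theta_i$, because $r_i$ is the identity on $\Gamma_i$.
\item[(b)] We have $\Theta_i\cap\Theta_l=\Theta_{\{i,l\}}$. Indeed, the relations $r_Ir_{I'}=r_{I\cup I'}$ show that the retractions descend to $\Theta$, and an element of the intersection is fixed by $r_ir_l$.
\end{itemize}

Let $\Gamma$ act diagonally on $T'=\{(t,\theta)\in T\times\Theta\mid\epsilon(t)=\epsilon(\theta)\}$. We measure $T'$ using counting measure in the second coordinate, and give $\Theta$ the push-forward of this measure. For $S=T'$ or $S=\Theta$, let $Z(S)$ be the complex with vertex set $\bigsqcup_i\Gamma_i\backslash S$ whose simplices are the non-empty subsets of the sets $\{\Gamma_0s,\ldots,\Gamma_ns\}$, $s\in S$. Each $\Gamma_i\backslash S$ is measured as a set of orbit representatives. The chain
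\[
z(S)=\sum_{s\in S}\epsilon(s)\,(\Gamma_0s,\ldots,\Gamma_ns)
\]
is a cycle, since the $i$th faces of the terms $s$ and $s_is$ cancel.

Put $N=|\Theta|/2$, so that $T'\to T$ is $N$-to-one. Let $f$ be a placement of the vertices of $Z$. Sending $\Gamma_i((\bx,j),\theta)$ to $f(x_i)$ defines a placement of the vertices of $Z(T')$, which carries $z(T')$ to $Nf_*z$. Thus $[z(T')]=N[z]$.

The projection $Z(T')\to Z(\Theta)$ is a covering. To see this, note that by (a) each $\Gamma_i$-orbit in $T'$ maps bijectively onto a coset of $\Theta_i$. So the projection respects the vertex measures and is surjective on closed stars. By (b), two points of a $\Gamma_i$-orbit in $T'$ lie in the same $\Gamma_l$-orbit as soon as their images in $\Theta$ do. So it is also injective on closed stars. The same bijections show that $z(\Theta)$ pulls back to $z(T')$.

The finite complex $Z(\Theta)$ has a second diffuse covering, the disjoint union of copies of itself indexed by $(X,\mu)$. Corollary \ref{cor:invariance} and Lemma \ref{lem:classes}(2) now give $[z(T')]=0$. Finally, rescaling the measure affects neither the involutions $s_i$ nor the group $\Theta$.
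\end{proof}

\begin{thm}\label{thm:groupoid}
We have $H_0(\cM)\cong\bR$ and $H_n(\cM)=0$ for all $n\geq1$.
\end{thm}
\begin{proof}
Degree zero was dealt with in \S\ref{sec:groupoids}. Let $n\geq1$, and represent a class by a cycle $z$ in a diffuse complex $Z$. Take $N$ as in Lemma \ref{lem:torsion}. Let $(Z',z')$ be the same complex and cycle with the measure divided by $N$, so that $N[z']=0$. The disjoint union of $N$ copies of $Z'$ is a diffuse covering of $Z$, and so is $Z$ itself. By Corollary \ref{cor:invariance}, $[z]=N[z']=0$.
\end{proof}

\begin{thm}[Theorem \ref{athm:A}]\label{thm:acyclic}
The group $\Aut(X,\mu)$ is acyclic.
\end{thm}
\begin{proof}
By Lemma \ref{lem:M}, this group is $F(\cM)$ and $\cM$ satisfies the hypotheses of Theorem \ref{thm:Li}. The result follows from Theorem \ref{thm:groupoid} and Corollary \ref{cor:Li}.
\end{proof}

\begin{rem}
The reflections used to kill a cycle need not preserve the countable equivalence relation on which it is supported. Our argument therefore does not calculate the homology of the full group of such a relation, even a hyperfinite one.
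\end{rem}

\subsection{Labels and slopes}

\begin{thm}[Theorem \ref{athm:C}]\label{thm:labels}
For every discrete group $G$, the homology $H_*(\A(G);\bZ)$ agrees additively, in positive degrees, with the free graded-commutative $\bQ$-algebra on $\bigoplus_{n\geq1}H_n(G;\bR)$.
\end{thm}
\begin{proof}
As in \cite{PW25}, we use the product groupoid $\cM\times G$. By compactness, an element of its full group is an element of $\Aut(X,\mu)$ together with a finite-valued labelling of $X$ by elements of $G$. So $F(\cM\times G)=\A(G)$. The groupoid has unit space $\hat X$, and it inherits minimality and comparison from $\cM$.

The bar complex of $G$ is free abelian, so the Eilenberg--Zilber and K\"unneth theorems apply. With Theorem \ref{thm:groupoid} they give $H_*(\cM\times G)\cong H_*(G;\bR)$. Now use Corollary \ref{cor:Li}.
\end{proof}

\begin{thm}[Theorem \ref{athm:D}]\label{thm:slopes}
The group $\A_\Delta$ is acyclic for every subgroup $\Delta\leq\bR_{>0}$.
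\end{thm}
\begin{proof}
By Theorem \ref{thm:acyclic} we may assume that $\Delta$ is non-trivial. Let $\cM_\Delta$ be the groupoid of germs on $\hat X$ of the partial bijections of $X$ that scale $\mu$ by a constant in $\Delta$. Then $F(\cM_\Delta)=\A_\Delta$. Any measurable set can be scaled into any set of positive measure, so $\cM_\Delta$ is minimal and has comparison.

Give $X\times\Delta$ the measure that equals $\delta\mu$ on $X\times\{\delta\}$. Let $\tilde C_*$ be the direct limit, over finite non-empty $S\subseteq\Delta$, of the complexes defined like $C_*(\cM)$ with $X\times S$ in place of $X$. Each $X\times S$ is a rescaled copy of $X$. By Theorem \ref{thm:groupoid}, the homology of $\tilde C_*$ is therefore $\bR$, concentrated in degree zero and given by total mass. Translation in the second factor makes $\Delta$ act on $\tilde C_*$, and the induced action on $\bR$ is multiplication.

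A partial bijection from $X\times\{\delta\}$ to $X\times\{\delta'\}$ preserves measure exactly when it scales $\mu$ by $\delta/\delta'$. Sorting chains by the $\Delta$-coordinate of their first vertex thus shows that $\tilde C_n\cong\bZ[\Delta]\otimes C_n(\cM_\Delta)$ is an induced module, and that the complex of coinvariants is $C_*(\cM_\Delta)$. Hence $H_*(\cM_\Delta)\cong H_*(\Delta;\bR)$, with the multiplication action on the coefficients. This is a degenerate case of the spectral sequence of \cite[Theorem 3.8]{Mat12}.

Since $\Delta$ is abelian, any $\delta\neq1$ acts on these homology groups both as the identity and as multiplication by $\delta$. So they all vanish, and Corollary \ref{cor:Li} applies.
\end{proof}

\subsection{Bounded cohomology}
Theorem \ref{thm:Li} carries no information about norms, so here we apply the reflections to the bar complex itself.

\begin{thm}[Theorem \ref{athm:B}]\label{thm:bounded}
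For each $n\geq1$ there is a constant $\kappa_n$ such that every real $n$-cycle $c$ in the bar complex of $\Aut(X,\mu)$ bounds a chain of $\ell^1$-norm at most $\kappa_n\|c\|_1$. Consequently, $\Aut(X,\mu)$ is boundedly acyclic.
\end{thm}
\begin{proof}
Write $c'\sim c''$ if $c'-c''$ bounds a chain whose norm is at most $\|c\|_1$ times a constant depending only on $n$.

Consider a flat bundle of diffuse probability spaces over a finite $\Delta$-complex. Once the fibres over the vertices are identified with $X$, it sends cycles of the complex to cycles of the bar complex. The standard prism and subdivision homotopies have norms that are bounded in each degree. So, for a cycle of norm $O(\|c\|_1)$, the image is unchanged up to $\sim$ if we alter the identifications or subdivide barycentrically. For a trivial bundle the image can be taken to be a multiple of $(1,\ldots,1)$, and hence it is $\sim0$.

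The cycle $c$ is the image of a cycle of the same norm in the finite $n$-dimensional $\Delta$-complex formed by its simplices and their faces. After three subdivisions we obtain a finite flag complex $Z$, a flat bundle $Z_0$ over $Z$, and a real cycle $u$ in $Z$ of norm $O(\|c\|_1)$ whose image is $\sim c$. Each vertex $v$ of $Z$ is the barycentre of a simplex of some dimension $d(v)\in\{0,\ldots,n\}$, and $d$ is injective on each simplex of $Z$.

Give $Z$ the counting measure, so that flat bundles are diffuse coverings, and let each vertex be its own colour. Let $E$ be the $\bZ/2$-vector space with basis indexed by $0,\ldots,n$, and let $e_v$ be the basis vector numbered $d(v)$. For $e\neq0$ let $Z_e$ be the trivial bundle. Apply Theorem \ref{thm:reflections} with $z=0$.

For a simplex $J$ of $Z$, let $E_J$ be the span of the independent vectors $e_v$, $v\in J$. Let $\Pi$ be the poset of pairs $(J,C)$, with $C$ a coset of $E_J$, ordered by inclusion in both entries. By (R2) and (R3), the involutions $t_v$, $v\in J$, coherently identify the fibres over $J$ of the bundles $Z_e$ with $e\in C$. By (R1), these identifications are compatible with passing to faces. So they define a flat bundle over the order complex of $\Pi$. Its pull-back along
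\[
j_e\colon\Sd Z\longrightarrow\Pi,\qquad J\longmapsto(J,\,e+E_J),
\]
is the bundle $Z_e$.

If the smallest member of a flag contains $v$, then $j_e$ and $j_{e+e_v}$ agree on that flag. Therefore $\sum_e(-1)^{|e|}(j_e)_*\Sd u=0$, where $|e|$ is the sum of the coordinates of $e$. Map this identity to the bar complex. The term with $e=0$ is $\sim c$, and each of the other $2^{n+1}-1$ terms is $\sim0$. Thus $c\sim0$, which is the first assertion.

For the second we use the argument of Matsumoto and Morita \cite{MM85}. Let $\omega$ be a bounded $(n+1)$-cocycle, with $n\geq1$. It vanishes on cycles, since these are boundaries. So $\partial b\mapsto\omega(b)$ is a well-defined functional on the $n$-cycles, of norm at most $\kappa_n\|\omega\|_\infty$. Any Hahn--Banach extension of it is a bounded primitive of $\omega$. Finally, $H^1_b(-;\bR)$ vanishes for every group.
\end{proof}

\begin{rem}
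The filling above is integral when $c$ is, so it gives a quantitative second proof of Theorem \ref{athm:A}.
\end{rem}

\end{document}
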